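\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\ii}{{\rm i}}\newcommand{\e}{\varepsilon}\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}\newcommand{\Om}{\Omega}\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}\newcommand{\cT}{\mathcal T}
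\newcommand{\cU}{\mathcal U}\newcommand{\fM}{\mathfrak M}
\newcommand{\be}{\mathbf e}\newcommand{\sW}{\mathsf W}\newcommand{\sbb}{\mathsf b}
\newcommand{\pp}[2]{(\!(#1,#2)\!)}
\newcommand{\meas}{\operatorname{meas}}\newcommand{\ran}{\operatorname{ran}}
\newcommand{\res}{\operatorname{res}}\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{\bf Large Lagrangian KAM tori for perturbations of\\ the dNLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We construct invariant tori of full dimension and of arbitrary size for small, smooth, semilinear Hamiltonian perturbations of the defocusing NLS equation on the circle. The perturbation need not be analytic, gauge invariant or translation invariant, and the equation has no external parameters. For any finite set of at least two sites, most finite gap tori persist, and each persisting torus is a limit of Lagrangian tori with rationally independent frequencies. The modes are opened one at a time. The key point is an open non-degeneracy condition on the infinite twist matrix which serves for all steps at once. To verify it we show that, at a finite gap torus, the Hessian of the dNLS Hamiltonian in the actions is a finite rank perturbation of a diagonal matrix.

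\tableofcontents

\section{Introduction}

The defocusing nonlinear Schr\"odinger (dNLS) equation
\begin{equation}\label{dnls}
\ii\pa_tu=-\pa_x^2u+2|u|^2u,\qquad x\in\T:=\R/2\pi\Z,
\end{equation}
has global Birkhoff coordinates $(z_a)_{a\in\Z}$ \cite{GK}. Its phase space is therefore the union of the invariant tori $\cT_I=\{|z_a|^2=I_a\ \forall a\}$. If the actions are supported in a finite set $S$, with values $\xi\in\Pi_S:=\R_{>0}^S$, the torus is called an $S$-gap torus. It is the image of a smooth embedding $u_\xi:\T^S\to C^\infty(\T,\C)$ and carries a linear flow with frequency vector $\om^{nls}(\xi)$. We study the perturbed equation
\begin{equation}\label{pnls}
\ii\pa_tu=-\pa_x^2u+\pa_{\bar u}G(x,u),\qquad G(x,u)=|u|^4+\e\,p(x,u),
\end{equation}
where $p:\T\times\C\to\R$ is $C^\infty$ in the real sense and otherwise arbitrary.

Berti, Kappeler and Montalto \cite{BKM} proved that, if $0\in S=-S$, most $S$-gap tori of any given size persist for small $\e$. These tori have finite dimension, and the threshold for $\e$ depends on the dimension. A typical torus of \eqref{dnls}, however, has all its actions positive. Our aim is to construct tori of this kind for \eqref{pnls}.

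\begin{definition}\label{def:lag}
A \emph{Lagrangian KAM torus} of \eqref{pnls} is a continuous injective map $U:\T^\Z\to C^\infty(\T,\C)$, where $\T^\Z$ has the product topology, together with a rationally independent sequence $\om\in\R^\Z$, such that:

\noindent$(a)$ $t\mapsto U(\ph+\om t)$ solves \eqref{pnls} for every $\ph\in\T^\Z$;

\noindent$(b)$ the derivatives $\pa_{\ph_a}U$ exist and are continuous, and for every $\ph$ their closed real span $\mathcal V$ in $L^2(\T,\C)$ is Lagrangian, that is, it is isotropic and $L^2=\mathcal V\oplus\ii\mathcal V$.
\end{definition}

Condition $(b)$ says that no normal direction is left. The solutions in $(a)$ are almost periodic and not quasi-periodic. Our main result is the following.

\begin{theorem}\label{main}
Let $p$ be smooth, $S\subset\Z$ finite with $|S|\ge2$, $\Pi\subset\Pi_S$ compact, and $\delta>0$. There are $\e_0>0$ and constants $C_s$ such that for any $0<\e\le\e_0$ there is a compact set $\Pi_\e\subset\Pi$ with $\meas(\Pi\setminus\Pi_\e)\le\delta$, and the following holds for every $\xi\in\Pi_\e$.

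\noindent$(i)$ Equation \eqref{pnls} has a smooth embedded invariant torus $u_{\xi,\e}:\T^S\to C^\infty(\T,\C)$ carrying a linear flow with a diophantine frequency vector $\om_{\xi,\e}$, and
\[
\|u_{\xi,\e}-u_\xi\|_{C^s(\T^S\times\T)}+|\om_{\xi,\e}-\om^{nls}(\xi)|\le C_s\e^{1/3}\qquad\forall s\ge0 .
\]
The equation linearized at this torus is reducible to constant coefficients, with real and pairwise distinct normal frequencies.

\noindent$(ii)$ For any $s\ge0$ and $\eta>0$, equation \eqref{pnls} has a Lagrangian KAM torus $(U,\om)$ with
\[
\sup_{\ph\in\T^\Z}\|U(\ph)-u_{\xi,\e}((\ph_k)_{k\in S})\|_{H^s}\le\eta ,
\]
and $\om_a=a^2+c+O(a^{-2})$ as $|a|\to\infty$, for some $c\in\R$.
\end{theorem}

\begin{corollary}\label{cor}
Let $\cT_I\subset H^s$, $s\in\Z_{\ge0}$, be any invariant torus of \eqref{dnls}, of finite or infinite dimension, and let $\eta>0$. For all sufficiently small $\e>0$, equation \eqref{pnls} has a Lagrangian KAM torus at Hausdorff distance at most $\eta$ from $\cT_I$ in $H^s$.
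\end{corollary}

\noindent{\em Comments:}
\begin{enumerate}
\item The threshold $\e_0$ is chosen once and serves for all the infinitely many modes that are opened.
\item Item $(i)$ removes the condition $0\in S=-S$ of \cite{BKM} and replaces the $2\times2$ blocks of that paper by a diagonal normal form. On the other hand, \cite{BKM} needs only finitely many derivatives of $p$ and includes $S=\{0\}$. Here the one-gap tori are covered only by Corollary \ref{cor}.
\item The amplitudes of the new modes decay very fast, at a rate which we do not quantify. We do not prove that tori with a prescribed decay of the actions persist, nor that the Lagrangian tori are typical in a measure theoretic sense.
\end{enumerate}

\noindent{\em Outline of the proof of Theorem \ref{main}:}
Order $\Z\setminus S=\{j_1,j_2,\dots\}$ so that $|j_1|\le|j_2|\le\cdots$, and put $S_n:=S\cup\{j_1,\dots,j_n\}$. From a family of reducible tori with sites $S_n$ we construct one with sites $S_{n+1}$, giving the mode $j_{n+1}$ a very small amplitude $r$. The frequencies can be moved only through the actions. Hence we need to control the twist matrix $\cA=(\pa\Om_a/\pa I_b)_{a,b\in\Z}$, including the entries of modes which are still closed.

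We never change coordinates nonlinearly, so the nonlinearity remains a local function of $u$. This gives a closed formula for $\cA$ in terms of the torus and its Floquet solutions. The formula shows that $\cA$ is a bounded operator on $\ell^2$ up to terms which depend on one index only, and that in the corresponding norm it changes arbitrarily little when a mode is opened. The linearized equation is reduced in an algebra of symbols with expansions up to order $a^{-4}$. The term of order $a^{-3}$ separates $\Om_a$ from $\Om_{-a}$ and, together with the term of order $a^{-2}$, controls the remaining resonances between high modes. All the transversality conditions of all the steps then follow from a single open condition on $(\Om,\cA)$, which holds at almost every $S$-gap torus.

\medskip
\noindent{\em Related results:}
KAM theory for finite gap solutions of arbitrary size goes back to Kuksin \cite{K}. For the dNLS equation the closest work is \cite{BKM}, and for quasi-linear perturbations of KdV see \cite{BKM2}. All these tori have finite dimension, as do the small tori of Kuksin and P\"oschel \cite{KP}.

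Infinite dimensional tori for NLS equations with external parameters were constructed by P\"oschel \cite{P} and Bourgain \cite{Bo}. The idea of obtaining them as limits of tori of increasing dimension is taken from \cite{P}; see also \cite{BeBi}. Without external parameters, Bernier, Gr\'ebert and Robert \cite{BGR} found small tori supported on sparse sets of modes for analytic nonlinearities $f(|u|^2)u$. Bernier and Procesi \cite{BP} recently removed the sparsity and obtained small Lagrangian tori for such nonlinearities, with at most one rational relation between the frequencies. Small tori on sparse sets for mKdV and Benjamin--Ono type equations are constructed in \cite{WY,H}. These four papers use analyticity and translation invariance, and the first two also gauge invariance. To our knowledge, Theorem \ref{main} is the first result on infinite dimensional tori near large finite gap tori, and the first one for a parameter-free NLS equation with a non-analytic or non-symmetric nonlinearity. It does not contain the theorems of \cite{BGR,BP}, because $\e_0$ depends on $\Pi$. The Lagrangian property in \cite{BP} is formulated with tangent cones and differs from ours.

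We borrow several ideas. From \cite{BGR} we take the normal form step which precedes each KAM step, and from \cite{BGR,BP} the principle that the twist must be controlled as an operator. The Newton scheme follows \cite{Z}, with the use of isotropy as in \cite{BB}. Expansions of the frequencies were used for higher order Melnikov conditions in \cite{KMo}. The differential $\Xi$ of Section \ref{sec:nls} is a classical tool of Whitham theory, cf.\ \cite{BiK}. The dNLS frequency map in infinitely many actions is studied by other methods in \cite{Mol}.

\medskip
\noindent{\em Organization:}
Section \ref{sec:pre} contains the functional setting and Section \ref{sec:nls} the properties of the integrable equation. The twist matrix is analyzed in Section \ref{sec:twist}. The Nash-Moser theorem is proved in Section \ref{sec:NM}, and the approximate tori to which it is applied are constructed in Section \ref{sec:open}. Section \ref{sec:meas} contains the measure estimates and Section \ref{sec:proof} the induction.

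\medskip
\noindent{\em Notations:}
All integrals over tori are averages. We put $\la a\ra=\max(1,|a|)$ and $\la\ell,h\ra=\max(1,|\ell|,|h|)$. The standard basis of sequences is $(1_a)_{a\in\Z}$. For a finitely supported $L\in\Z^\Z\setminus\{0\}$ let $\la L\ra$ be the maximum of $|L|_1$ and of the numbers $|a|$ with $L_a\ne0$. For a family depending on a parameter, a norm means the supremum plus the Lipschitz constant, unless we write $\sup$. A Lipschitz family is one for which all the norms in question are finite. We write $\pa_k=\pa_{\ph_k}$, and ${\rm c.c.}$ for the complex conjugate.

\section{Functional analytic prerequisites}\label{sec:pre}

\subsection{Functions and symbols}

We identify $u$ with $(u,\bar u)$ and extend multilinear maps to $\C^2$-valued functions. Conjugation is $\overline{(v_1,v_2)}=(\bar v_2,\bar v_1)$, and ``real'' refers to this conjugation. Put
\[
\be_a^+=(e^{\ii ax},0),\qquad \be_a^-=(0,e^{-\ii ax}),\qquad \sigma(v,w)=\ii\int_\T(v_1w_2-v_2w_1)\,dx .
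\]
Equation \eqref{pnls} reads $\pa_tu=Du+F(u)$, where $D\be_a^\pm=\mp\ii a^2\be_a^\pm$ and $F=(-\ii\pa_{\bar u}G,\ii\pa_uG)$.

Fix a finite set $\Sigma\subset\Z$ and let $d=|\Sigma|$. For functions on $\T^\Sigma\times\T$ put
\[
\|v\|_s=\sum_{\ell,b}\la\ell,b\ra^s|\hat v(\ell,b)|,\qquad \pp vw=\int_{\T^\Sigma}\sigma(v,w)\,d\ph .
\]
These norms satisfy the usual interpolation and tame product estimates. By Moser's estimate in Sobolev spaces, $\|F(u)\|_s\le C_s(1+\|u\|_{s+d+1})$ when $\|u\|_{d+1}$ is bounded, and the same holds for the derivatives of $F$.

Let $\cB$ be the Hilbert space of sequences
\[
f(a)=\sum_{i=0}^4c_i(f)\,a^{-i}+\la a\ra^{-4}\rho(a),\qquad\rho\in\ell^2(\Z),
\]
with norm $(\sum|c_i|^2+|\rho|_2^2)^{1/2}$. At $a=0$ the negative powers are set equal to $0$. It is an algebra under pointwise multiplication. Taylor's formula for $|a|>2|h|$, and a trivial bound for $|a|\le2|h|$, show that $\|f(\cdot+h)\|_\cB\le C\la h\ra^5\|f\|_\cB$.

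A \emph{symbol} is a family of operators $X(\ph)$ of the form
\[
X(\ph)(e^{\ii bx}v)=\sum_{\ell,h}e^{\ii\ell\cdot\ph}e^{\ii(b+h)x}X^{\ell,h}(b)v,\qquad v\in\C^2,\quad X^{\ell,h}\in\cB^{2\times2},
\]
such that $\|X\|_s:=\sum\la\ell,h\ra^s\|X^{\ell,h}\|_\cB<\infty$ for all $s$. Multiplication by a smooth matrix function is a symbol. We also put $|X|_s:=\|X\|_s+\|[D,X]\|_s$, and define $X^\sigma$ by $\sigma(Xv,w)=\sigma(v,X^\sigma w)$. Since
\begin{equation}\label{comp}
(XY)^{\ell,h}(b)=\sum_{\ell',h'}X^{\ell-\ell',h-h'}(b+h')\,Y^{\ell',h'}(b),
\end{equation}
we have
\begin{equation}\label{tame}
\begin{gathered}
\|XY\|_s\le C_s(\|X\|_s\|Y\|_5+\|X\|_0\|Y\|_{s+5}),\qquad \|X^\sigma\|_s\le C_s\|X\|_{s+5},\\
\|Xv\|_s\le C_s(\|X\|_s\|v\|_0+\|X\|_0\|v\|_s).
\end{gathered}
\end{equation}
The first two estimates also hold for $|\cdot|_s$. The loss in the product falls on the right factor only. Writing $X^k=X^{k-1}X$ we therefore get $|e^X-{\rm Id}|_s\le C_s|X|_{s+5}$ if $|X|_5\le1$. All these estimates hold for families. We denote by $\Pi_N$ the truncation to $\la\ell,b\ra\le N$ for functions and to $\la\ell,h\ra\le N$ for symbols. A symbol is \emph{Hamiltonian} if it is real and $X^\sigma=-X$. A \emph{frame} is a real invertible symbol $\Phi$ with $\Phi^{-1}=\Phi^\sigma$ and $|\Phi|_s<\infty$ for all $s$.

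\subsection{Approximate and reducible tori}

Let $\cB_0$ be the space of real $f\in\cB$ with $c_1(f)=0$, and $\cO:=(a^2)_{a\in\Z}+\cB_0$. For $\Om\in\cO$ we write $c_i(\Om)$ and $\|\Om\|$ for the coefficients and the norm of $\Om-(a^2)$. Let $\E$ be the span of the $\be_k^\pm$, $k\in\Sigma$.

An \emph{approximate torus} with sites $\Sigma$ is a quadruple $Z=(u,\Phi,\Om,\Lambda_0)$. Here $u$ is a smooth real function on $\T^\Sigma\times\T$, $\Phi$ is a frame, $\Om\in\cO$, and $\Lambda_0$ is a constant Hamiltonian matrix on $\E$. We put $\om=(\Om_k)_{k\in\Sigma}$ and define the normal form $\Lambda$ by $\Lambda|_\E=\Lambda_0$ and $\Lambda\be_a^\pm=\mp\ii\Om_a\be_a^\pm$ for $a\notin\Sigma$. The errors $E$, $R$ and the linearized operator $\cL$ are defined by
\begin{equation}\label{errors}
E=\om\cdot\pa u-Du-F(u),\qquad \cL=\om\cdot\pa-D-F'(u),\qquad \Phi^{-1}\cL\Phi=\om\cdot\pa-\Lambda-R .
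\end{equation}
Then $R$ is a Hamiltonian symbol. The operator $\cL$ satisfies $\cL\pa_ku=\pa_kE$, and integration by parts gives
\begin{equation}\label{ids}
\pp{\cL v}{w}=\pp{\cL w}{v},\qquad \pp{E}{\pa_ku}=0,\qquad \pp{\pa_ku}{\pa_lu}=0 .
\end{equation}
The \emph{actions} of $u$ are $I_k(u)=\frac12\pp{\pa_ku}{u}$.

For a function $y$ let $y_0\in\E$ be the $\ph$-average of its $\E$-component. For a symbol $X$ let $[X]$ be the $\ph$-average of the part of $X$ that consists of the block $\E\to\E$ and of the diagonal entries $\be_a^\pm\to\be_a^\pm$, $a\notin\Sigma$. Finally put $\sW=(\Phi^{-1}\pa_ku)_{k\in\Sigma}$ and $W=\sW_0$, a linear map $\R^\Sigma\to\E$ with columns $W_k$.

We call $Z$ a \emph{reducible torus} if $E=0$, $R=0$, $\sW=W$, and $W$ is injective. Then $\ran W$ is Lagrangian in $\E$ by \eqref{ids}, and $\Lambda_0W=0$. Hence $\Lambda_0\E\subset\ran W$ and $\Lambda_0^2=0$. The \emph{order} of an integer vector $L$ is $\sum_{a\notin\Sigma}|L_a|$. We say that $Z$ is \emph{$(\gamma,\tau)$-diophantine} if
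\begin{equation}\label{dio}
|L\cdot\Om|\ge\gamma\la L\ra^{-\tau}
\end{equation}
for all $L\ne0$ of order at most $3$.

\begin{lemma}\label{lem:res}
For any approximate torus, the diagonal of $[R]$ has no term of order $a^{-1}$. Hence $\Lambda+[R]$ is again a normal form with frequencies in $\cO$.
\end{lemma}

\begin{proof}
Let $\res X$ be the coefficient of $b^{-1}$ in $\tr X^{0,0}(b)$ (the noncommutative residue). For a Hamiltonian symbol it is twice the coefficient of $a^{-1}$ in the averaged diagonal entry $\be_a^+\to\be_a^+$. So $\res(\Lambda-D)=0$, and we have to prove that the residue of
\[
\Lambda-D+R=(\Phi^{-1}D\Phi-D)+\Phi^{-1}F'(u)\Phi-\Phi^{-1}\om\cdot\pa\Phi
\]
vanishes. The coefficient of $b^{-1}$ in an asymptotic Laurent expansion is invariant under shifts of $b$. By \eqref{comp}, $\res(XY-YX)=0$ for symbols $X,Y$, and also for $Y=D\Phi$, whose expansion extends down to $b^{-2}$. This disposes of the first two terms, since $\res F'(u)=0$. Modulo $b^{-2}$, symbols multiply as matrix functions of $(\ph,x)$. If $\Phi=\phi_0+\phi_1b^{-1}+\cdots$, the residue of $\Phi^{-1}\pa_k\Phi$ is thus the average of $\pa_k\tr(\phi_0^{-1}\phi_1)$, which is zero.
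\end{proof}

\begin{lemma}\label{lem:lin}
Let $W$, $\Lambda_0$ be bounded, let the singular values of $W$ be at least $c\varrho$, and let $|\sigma(W,W)|+|\Lambda_0W|\le\eta\le\varrho^3$, with $\varrho$ small. Then each real $y\in\E$ can be written as $y=W\alpha+y'$ with
\[
|\alpha|\le C\varrho^{-C_*}|y|,\qquad |y'|\le C\varrho^{-C_*}(|\sigma(W,y)|+\eta|y|).
\]
Moreover $|\Lambda_0^2|\le C\varrho^{-C_*}\eta$. The exponent $C_*$ is absolute, also for families, and one may take $C_*=3$ for the supremum norms.
\end{lemma}

\begin{proof}
Write $\sigma(v,w)=(Jv,w)$ with an orthogonal complex structure $J$. The Gram matrix of $(W,JW)$ is ${\rm diag}(W^tW,W^tW)+O(\eta)$, so $y=W\alpha+JW\beta$ with $|\alpha|+|\beta|\le C\varrho^{-1}|y|$. The identity $\sigma(W,y)=W^tW\beta+O(\eta|\alpha|)$ bounds $y'=JW\beta$. For the last claim take $y=\Lambda_0v$ and use $\sigma(W,\Lambda_0v)=-\sigma(\Lambda_0W,v)$.
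\end{proof}

\subsection{Homological equations}

Put $\cT X=\om\cdot\pa X-[\Lambda,X]$.

\begin{lemma}\label{lem:hom}
Let $\|\Om\|+|\Lambda_0|\le C_0$. There is $C_1=C_1(C_0,\Sigma)$ with the following property. Assume that $N\ge C_1$, $0<\delta<1$, $\sup|\Lambda_0^2|\le\delta^3/C_1$, and $|L\cdot\Om|\ge\delta$ for all $L\ne0$ of order at most $2$ with $\la L\ra\le C_1N^2$.

\noindent$(i)$ If $Y=\Pi_NY$ and $[Y]=0$, then $\cT X=Y$ has a solution with $[X]=0$, $X=\Pi_{2N}X$ and $|X|_s\le C_sN^{C_1}\delta^{-6}\|Y\|_s$. It is Hamiltonian if $Y$ is.

\noindent$(ii)$ If $y=\Pi_Ny$, then $(\om\cdot\pa-\Lambda)\zeta=y-y_0$ has a solution $\zeta=:\cG y$ with $\zeta_0=0$ and $\|\zeta\|_s\le C_sN^{C_1}\delta^{-6}\|y\|_s$.

\noindent Only those $L$ are used whose restriction to $\Sigma$ is a Fourier mode of the right hand side.
\end{lemma}

\begin{proof}
The operator $\cT$ acts separately on each Fourier mode $\ell$ and on each block between two of the spaces $\E$, $\C\be_a^\pm$. On a block it equals $z-\mathcal N$, where $z=\ii L\cdot\Om$ and $\mathcal N$ is zero, a one-sided multiplication by $\pm\Lambda_0$, or ${\rm ad}\,\Lambda_0$. One has $L=0$ only on the blocks retained by $[\,\cdot\,]$. Since $\|\mathcal N^3\|\le C|\Lambda_0^2|$, the inverse $(z^2+z\mathcal N+\mathcal N^2)(z^3-\mathcal N^3)^{-1}$ has norm at most $C\delta^{-3}$. Take $b_0=CN^2$ with $C$ large. This treats the entries $X^{\ell,h}(b)$ with $|b|<b_0$, because a sequence supported there has $\cB$-norm at most $Cb_0^5$ times its supremum.

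For $|b|\ge b_0$ only normal sites occur. On the diagonal of the $2\times2$ matrix with $h=0$, the divisor is $\om\cdot\ell$, and the corresponding entry of $[D,X]$ is zero. Otherwise the divisor is $\pm(\mathfrak q+g)$, where $\mathfrak q=2hb+h^2$ or $\mathfrak q=b^2+(b+h)^2$, and $\|g\|_\cB\le CN^5$, $\sup|g|\le CN$. The corresponding entry of $[D,X]$ is that of $X$ times $\pm\ii\mathfrak q$. On $|b|\ge b_0$ the sequence $t=g/\mathfrak q$ satisfies $|t|\le\min(\frac12,CN/|b|)$, and the $\cB$-norms of $t$ and $1/\mathfrak q$ are polynomial in $N$. The identity $(1+t)^{-1}=\sum_{i\le4}(-t)^i+(-t)^5(1+t)^{-1}$ gives a polynomial bound in $\cB$ for $\mathfrak q/(\mathfrak q+g)$ and for $1/(\mathfrak q+g)$.

For differences in the parameter use $\Delta X=\cT^{-1}(\Delta Y-(\Delta\cT)X)$, which costs a second factor $\delta^{-3}$. As $\cT$ commutes with conjugation and with $X\mapsto X^\sigma$, uniqueness shows that $X$ is Hamiltonian if $Y$ is. The proof of $(ii)$ is the same as that for $|b|<b_0$.
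\end{proof}

If $\Lambda_0^2=0$ and \eqref{dio} holds, a dyadic decomposition shows that $\cT^{-1}$ and $\cG$ act on all smooth right hand sides, with a finite loss of derivatives.

\section{Normal form of the dNLS equation}\label{sec:nls}

\subsection{Birkhoff coordinates and frequencies}

We recall known facts, rescaled to the period $2\pi$. The coordinates are labelled so that the linear part of the Birkhoff map is the Fourier transform. Let $H_1=\int|u|^2$ and $H_3=\int(|u_x|^2+|u|^4)$.

\begin{theorem}[\cite{GK,KST}]\label{thm:birk}
There is a symplectic map $\Psi$, which is a real analytic diffeomorphism $h^s\to H^s$ for each $s\in\Z_{\ge0}$, such that $H_3\circ\Psi$ is a real analytic function of the actions $I_a=|z_a|^2$. The mass and the momentum are $\sum I_a$ and $\sum aI_a$. The map $z\mapsto\Psi(z)-\sum z_ae^{\ii ax}$ is real analytic from $h^1$ to $H^2$.
\end{theorem}

We also use the quasi-momentum $q$ of the Zakharov--Shabat operator; see \cite{GK} and \cite[Sections 2, 3]{KM}, where $F=-\ii\pi q$. Let $T$ be finite and $I\in\R_{\ge0}^T$. The spectral gaps are disjoint real intervals $J_k$, $k\in\Z$, with midpoints $\lambda_k=k+o(1)$ and half-lengths $\sqrt{\varkappa_k}$, and $\varkappa_k>0$ if and only if $I_k>0$. Let $w_k=\sqrt{(\lambda-\lambda_k)^2-\varkappa_k}\sim\lambda$, and let $\Gamma_k$ be a circuit around $J_k$. The function $q$ is holomorphic outside the open gaps. Near $J_k$ one has $q-k=w_k\beta_k$ with $\beta_k$ holomorphic, and $q'(\lambda_k)\ne0$ if $\varkappa_k=0$. Furthermore
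\begin{equation}\label{quasi}
q=\lambda-2\sum_{i\ge1}H_i\lambda^{-i}\quad\text{near }\infty,\qquad I_k=-\frac1{4\pi\ii}\oint_{\Gamma_k}q\,d\lambda ,
\end{equation}
where the $H_i$ are the Hamiltonians of the NLS hierarchy. The quantities $q,\lambda_k,\varkappa_k$ are analytic in the potential and depend only on the actions. Hence they are analytic in $I$, up to the boundary of $\R_{\ge0}^T$.

Put
\[
\Om^0_a=\pa_{I_a}H_3,\qquad \nu_a=\Om_a^0-a^2-4H_1,\qquad B_{ab}=-\pa_{I_b}\nu_a,\qquad \cA^0_{ab}=\pa_{I_a}\pa_{I_b}H_3=4-B_{ab}.
\]

\begin{proposition}\label{prop:freq}
The map $\Om^0:\R_{\ge0}^S\to\cO$ is real analytic, $c_0=4H_1$, and $\Om^0_a$ has a convergent expansion in $1/a$ for large $|a|$. For $\xi\in\R_{\ge0}^S$, $a\notin S$ and $b\in\Z$,
\begin{equation}\label{schur}
B_{ab}=\sum_{k\in S}t_{ak}B_{kb}+d_a\delta_{ab},\qquad t_{ak}=O(a^{-2}),\qquad d_a\to2\quad\text{as }|a|\to\infty,
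\end{equation}
where $t_{ak}$, $d_a$ are analytic in $\xi$. At $\xi=0$ one has $B=2\,{\rm Id}$ and $d_a=2$. On the edge $\xi=t1_k$,
\begin{equation}\label{edge}
\Om^0_{k+m}=k^2+2t+2km+|m|\sqrt{m^2+4t},\qquad c_2=-2t^2,\qquad c_3=-4kt^2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $T\supset S$ be finite. There is a unique function $\cE$, holomorphic outside the open gaps, with $\cE=\lambda^2+O(\lambda^{-1})$ and $\cE'=P/\prod_{k\in T}w_k$ for a polynomial $P$. Indeed, the two leading coefficients of $P$ are prescribed, and the other $|T|$ must solve $\oint_{\Gamma_k}\cE'=0$, $k\in T$. A real solution of the homogeneous system has degree less than $|T|$ and a zero in each $J_k$, so it vanishes. Thus $\cE$ is analytic in $I$, and it does not change when sites with zero action are added to $T$. Near $J_k$ we have $\cE-\epsilon_k=w_k\alpha_k$ with $\alpha_k$ holomorphic. The constant $\epsilon_k=\frac1{2\pi\ii}\oint_{\Gamma_k}\cE/w_k$ is analytic in $I$.

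Let $\delta$ be a derivative in $I\in\R^T_{\ge0}$. The function $(\cE-\epsilon_k)\delta q=w_k\alpha_k\,\delta(w_k\beta_k)$ is holomorphic near $J_k$. Computing $\oint\cE\,\delta q$ on a large circle and using \eqref{quasi}, we get $\delta H_3=\sum\epsilon_k\delta I_k$. So $\Om_k^0=\epsilon_k$, and $\Om_a^0=\cE(\lambda_a)$ at a closed gap, where $q(\lambda_a)=a$. Hence $\Om^0_a=\cE\circ q^{-1}(a)$ for large $|a|$. This gives the expansion, the analyticity and $c_0=4H_1$. Also $2\pi\ii c_1=\sum_k\oint_{\Gamma_k}(\cE-\epsilon_k)q'=0$. For one gap, $q=k+w_k$ with $\lambda_k=k$, $\varkappa_k=4t$, and $\cE=(\lambda+k)w_k+k^2+2t$. This gives \eqref{edge}.

Now let $\Xi=q'\delta\cE-\cE'\delta q$. It tends to $4\delta H_1$ at infinity. Near $J_k$, omitting the index,
\begin{equation}\label{Xi}
\Xi-q'\delta\epsilon=ww'(\beta\delta\alpha-\alpha\delta\beta)+w\,\delta w\,(\alpha\beta'-\alpha'\beta)+w^2(\beta'\delta\alpha-\alpha'\delta\beta),
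\end{equation}
which is holomorphic. By Cauchy's formula,
\[
\Xi-4q'\delta H_1=\sum_{k\in T}\chi_k\,\delta\nu_k,\qquad \chi_k(\lambda)=\frac1{2\pi\ii}\oint_{\Gamma_k}\frac{q'(t)\,dt}{\lambda-t}=O(\lambda^{-2}).
\]
At $I=\xi\in\R_{\ge0}^S$ we have $\chi_k=0$ for $k\notin S$. Evaluate at $\lambda_a$, $a\in T\setminus S$. There the right hand side of \eqref{Xi} equals $\frac14(\cE''q'-\cE'q'')\delta\varkappa_a$, and \eqref{quasi} gives $\delta I_a=\frac14q'\delta\varkappa_a$. Therefore
\[
\delta\nu_a=\sum_{k\in S}\frac{\chi_k(\lambda_a)}{q'(\lambda_a)}\,\delta\nu_k-\Big(\frac{\cE'}{q'}\Big)'(\lambda_a)\,\delta I_a .
\]
As $T$ is arbitrary, this is \eqref{schur}. At $\xi=0$ we may take $S=\emptyset$, $q=\lambda$, $\cE=\lambda^2$.
\end{proof}

\begin{corollary}\label{cor:gen}
Let $|S|\ge2$. For almost every $\xi\in\Pi_S$ the following holds.
\begin{itemize}
\item[\rm(G1)] $L\cdot\Om^0+\mu c_0\notin\Z$ for all finitely supported $L\in\Z^\Z$ and $\mu\in\Z$ with $(L,\mu)\ne0$.
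\item[\rm(G2)] The matrices $(\cA^0_{ab})_{a,b\in S_n}$, $n\ge0$, are invertible.
\item[\rm(G3)] $B-2\,{\rm Id}$ is compact on $\ell^2$, and $B$ is injective.
\item[\rm(G4)] $\nabla_\xi c_2$ and $\nabla_\xi c_3$ are linearly independent.
\end{itemize}
\end{corollary}

\begin{proof}
Each claim reduces to the non-vanishing of countably many analytic functions on $\R^S_{\ge0}$.

(G1) Suppose that $L\cdot\Om^0+\mu c_0$ is constant. The functions $1$, $t$ and $\sqrt{m^2+4t}$, $m\ge1$, are linearly independent. By \eqref{edge}, $L_{k+m}=-L_{k-m}$ for all $k\in S$, $m\ge1$. So the finite support of $L$ is symmetric about two different points, and $L=0$. Then $\mu=0$.

(G2) At $\xi=0$ the matrix is $(4-2\delta_{ab})$, which is invertible.

(G3) By \eqref{schur} and symmetry, $B_{kb}=O(b^{-2})$ for $k\in S$. Thus $B$ is the sum of ${\rm diag}(d_a)$ and a bounded operator of finite rank. If $Bv=0$, then $d_av_a=0$ for $a\notin S$. For almost every $\xi$ all $d_a$ and $\det(B_{kl})_{k,l\in S}$ are nonzero, and then $v=0$.

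(G4) Otherwise $c_3$ is a function of $c_2$ near a point $t1_k$, $t>0$, $k\in S$. By \eqref{edge} this function is $c_3=2kc_2$. By analyticity the identity holds everywhere, which contradicts \eqref{edge} on another edge.
\end{proof}

\subsection{The linearized equation}

Define $\cR_k(\theta)$ by $\cR_k(\theta)\be_k^\pm=e^{\mp\ii\theta}\be_k^\pm$, leaving the other basis vectors fixed. Let $z(\ph)=(\sqrt{\xi_k}e^{-\ii\ph_k})_{k\in S}$ and $u_\xi=\Psi(z(\ph))$. Since $\Psi$ is symplectic, $I_k(u_\xi)=\xi_k$.

\begin{lemma}\label{lem:base}
Let $\cK\subset\Pi_S$ be a compact set on which $\om^{nls}$ is diophantine with fixed constants. Then the $u_\xi$, $\xi\in\cK$, are part of a Lipschitz family of reducible tori of \eqref{dnls} with frequencies $\Om^0$.
\end{lemma}

\begin{proof}
Put $\Phi=d\Psi(z(\ph))\prod_{k\in S}\cR_k(\ph_k)$. In Birkhoff coordinates the linearized equation is explicit, and it shows that $E=0$, $R=0$ and $\sW=W$ for a suitable $\Lambda_0$. We may multiply the normal columns by constant phases. It remains to prove that $\Phi$ is then a symbol. The bound on $[D,\Phi]$ follows from \eqref{errors}.

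Each column is smooth, so it suffices to consider $\Phi\be_a^+=e^{\ii ax}(f,g)$ for large $|a|$. By the formula for the momentum, translation by $y$ multiplies $z_a$ by $e^{\ii ay}$. Hence $\pa_x(f,g)=-\sum_{k\in S}k\,\pa_k(f,g)$. Since $d\Psi$ is analytic with values in the bounded operators on $L^2$, all derivatives of $(f,g)$ in $(\ph,x,\xi)$ are bounded uniformly in $a$. Let $\psi$ be any derivative of $(f-1,g)$. The last statement of Theorem \ref{thm:birk} gives $\|e^{\ii ax}\psi\|_{H^2}\le C|a|$, so $\psi=O(1/a)$.

Divide $(f,g)$ by the average of $f$. With $V=4|u|^2-4H_1$, which has zero $x$-average, the eigenvalue equation reads
\begin{align*}
(\nu_a+\ii\om\cdot\pa)f&=-2\ii af_x-f_{xx}+Vf+2u^2g,\\
-(2a^2+8H_1+\nu_a+\ii\om\cdot\pa)g&=-2\ii ag_x-g_{xx}+Vg+2\bar u^2f .
\end{align*}
Suppose that $f,g$ have expansions in $1/a$ with remainder $O(a^{-i})$, in all Lipschitz norms. This holds for $i=1$. The second equation gives such an expansion for $g$ with remainder $O(a^{-i-1})$. The first one does so for $f-\underline f$, where $\underline f$ is the $x$-average. Its $x$-average is
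\[
\ii\om\cdot\pa\underline f=\underline{V(f-\underline f)+2u^2g}-\nu_a\underline f .
\]
Since $\nu_a=O(a^{-2})$, $\om$ is diophantine and $\underline f$ has average $1$, the same follows for $\underline f$. So $f,g$ have expansions to all orders. The column itself is recovered, up to a constant phase, by multiplying with $(\iint(|f|^2-|g|^2))^{-1/2}$.
\end{proof}

\section{The twist matrix}\label{sec:twist}

In this section $Z$ is a diophantine reducible torus with sites $\Sigma\supset S$. For $a\notin\Sigma$ put $e_a=e_a^+=\Phi\be_a^+$ and $e_a^-=\bar e_a$, so that $\cL e_a=\ii\Om_ae_a$ and $\pp{e_a}{\bar e_a}=\ii$. Let
\[
G_i[v_1,\dots,v_i]=\iint d^iG(x,u)[v_1,\dots,v_i]=\pp{F^{(i-1)}[v_1,\dots,v_{i-1}]}{v_i},
\]
where the derivatives of $F$ are taken at $u$.

\subsection{Formula for the twist}

For $b\notin\Sigma$ put $g^b_k=\pp{\pa_ke_b}{\bar e_b}$ and $y^b=\Phi^{-1}F''[e_b,\bar e_b]$. Consider the system
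\begin{equation}\label{hartree}
\cL w^b+\om^b\cdot\pa u=F''[e_b,\bar e_b],\qquad \pp{\pa_ku}{w^b}=-g_k^b\quad(k\in\Sigma)
\end{equation}
for a function $w^b$ and a vector $\om^b\in\R^\Sigma$. Differentiating $\cL e_b=\ii\Om_be_b$ in $\ph_k$ and pairing with $\bar e_b$ gives $G_3[\pa_ku,e_b,\bar e_b]=0$. So $y_0^b\in\ran W$. Let $\zeta^b\in\E$ be the solution of minimal norm of $\sigma(W_k,\zeta^b)=-g_k^b$, $k\in\Sigma$. Then \eqref{hartree} is solved by
\[
w^b=\Phi(\cG y^b+\zeta^b),\qquad W\om^b=y_0^b+\Lambda_0\zeta^b ,
\]
uniquely up to adding a combination of the $\pa_ku$ to $w^b$. For $a,b\notin\Sigma$ we define
\begin{align}
h_{ab}&=G_3[w^b,e_a,\bar e_a]-\om^b\cdot g^a
=\pp{y^a}{\cG y^b}+\sigma(y_0^a,\zeta^b)+\sigma(y_0^b,\zeta^a)+\sigma(\Lambda_0\zeta^b,\zeta^a),\label{hab}\\
x^\pm_{ab}&=\pp{\bar f}{v^\pm},\qquad f=F''[e_a,e_b^\pm],\qquad (\cL-\ii\Om_a\mp\ii\Om_b)v^\pm=f ,\label{xab}
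\end{align}
where $x^-_{ab}$ is defined only for $a\ne b$. The equations for $v^\pm$ are uniquely solvable by \eqref{dio}. Finally we set
\begin{equation}\label{Aperp}
\cA^\perp_{ab}=h_{ab}+(1-\tfrac12\delta_{ab})\big(G_4[e_a,\bar e_a,e_b,\bar e_b]+x^+_{ab}\big)+(1-\delta_{ab})\,x^-_{ab}.
\end{equation}
By \eqref{ids} all these terms are real, and $x^-_{ba}=\overline{x^-_{ab}}$. So $\cA^\perp$ is symmetric.

Suppose that $Z$ belongs to a Lipschitz family parametrized by its actions, $I_k(u)=\xi_k$. By the theorems of Kirszbraun and Rademacher, $\Om$, $u$ and the $e_b$ are differentiable at almost every $\xi$, as maps into $\cO$ and into Sobolev spaces. At such a point, assumed to be a density point, we define the \emph{twist matrix} $\cA$ by
\[
\cA_{ak}=\pa_{\xi_k}\Om_a\quad(a\in\Z,\ k\in\Sigma),\qquad \cA_{kb}=\cA_{bk},\quad \cA_{ab}=\cA^\perp_{ab}\quad(k\in\Sigma,\ a,b\notin\Sigma).
\]

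\begin{lemma}\label{lem:twist}
Let $b\notin\Sigma$. Let $u(r)$ and $e_a(r)$, $a\notin\Sigma\cup\{b\}$, be functions of $(\ph,\theta,x)$ that are smooth in $r$, with $e_a(0)=e_a$ and
\[
u(r)=u+r(e_be^{-\ii\theta}+{\rm c.c.})+O(r^2),\qquad I_k(u(r))=I_k(u)+O(r^3)\quad(k\in\Sigma).
\]
Let $\Om(r)=\Om+r^2\Om'+O(r^3)$, where $\Om_b(r)$ is the frequency of $\theta$. If $E(r)=O(r^4)$ and $(\cL(r)-\ii\Om_a(r))e_a(r)=O(r^3)$, then $\Om'_a=\cA_{ab}$ for all $a\in\Z$.
\end{lemma}

\begin{proof}
Consider the coefficient of $r^2$ in $u(r)$. Its $\theta$-average, together with $(\Om'_k)_{k\in\Sigma}$, solves \eqref{hartree}; the second equation there is the condition on the actions. Its harmonic $e^{-2\ii\theta}$ is $\frac12v^+$, with $v^+$ as in \eqref{xab} for $a=b$. The harmonic $e^{-\ii\theta}$ of the equation at order $r^3$ is, for some function $v$,
\[
(\cL-\ii\Om_b)v+\om^b\cdot\pa e_b-\ii\Om_b'e_b=F''[w^b,e_b]+\tfrac12F''[v^+,\bar e_b]+\tfrac12F'''[e_b,e_b,\bar e_b].
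\]
Pairing with $\bar e_b$ removes the first term and gives $\Om_b'=\cA^\perp_{bb}$.

For $a\ne b$, the harmonics $e^{\mp\ii\theta}$ of $\pa_re_a(0)$ are $v^\pm$. The $\theta$-average of the eigenvalue equation at order $r^2$ is
\[
(\cL-\ii\Om_a)v+\om^b\cdot\pa e_a-\ii\Om_a'e_a=F''[w^b,e_a]+F'''[e_b,\bar e_b,e_a]+F''[\bar e_b,v^+]+F''[e_b,v^-].
\]
Pairing with $\bar e_a$ gives $\Om'_a=\cA^\perp_{ab}$.

Finally let a dot denote $\pa_{\xi_k}$. Then $\cL\dot u=-\dot\om\cdot\pa u$ and $\pp{\pa_lu}{\dot u}=\delta_{kl}$. Differentiating the equation of $e_b$ gives $\dot\Om_b=G_3[\dot u,e_b,\bar e_b]-\dot\om\cdot g^b$. Pairing \eqref{hartree} with $\dot u$ gives the same expression for $\om_k^b=\Om_k'$.
\end{proof}

Applying the lemma to $u(r)=\Psi(z(\ph)+re^{-\ii\theta}1_b)$, we see that the twist matrix of the family of Lemma \ref{lem:base} is $\cA^0$ at its diophantine points.

\subsection{Estimates of the twist}

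Let $\fM_0$ be the space of real matrices
\[
\cA_{ab}=\kappa+\alpha_a+\beta_b+K_{ab},\qquad \alpha,\beta\in\ell^2,\quad K\in\mathcal L(\ell^2),
\]
normed by the infimum of $|\kappa|+|\alpha|_2+|\beta|_2+\|K\|$. Let $\fM$ be the subspace of matrices whose columns with index in $S$ belong to $\cB_0$, with the norms of these columns added. For a Banach space $Y$ let $\ell^2_*(Y)$ be the space of sums of a constant sequence and a sequence in $\ell^2(Y)$. We use three obvious facts. Bounded multilinear maps, applied termwise, preserve $\ell^2_*$. A bounded bilinear form evaluated on two sequences in $\ell^2_*$ gives a matrix in $\fM_0$. Changing a row or a column costs the $\ell^2_*$-norm of the change, and changing the diagonal costs its supremum.

\begin{proposition}\label{prop:cont}
The matrix $\cA^\perp$ belongs to $\fM_0$. Among reducible tori with the same sites and the same constants $\gamma,\tau$, it depends continuously on $Z$ and on $G\in C^\infty$.
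\end{proposition}

\begin{proof}
The sequence $\phi_a=e^{-\ii ax}e_a$ belongs to $\ell^2_*$ for each norm $\|\cdot\|_s$, with bound $C\|\Phi\|_s$. The exponentials cancel in $y^a$, in $g^a$ and in $e_a\otimes\bar e_a$. So these sequences and $\zeta^a$ belong to $\ell^2_*$. This treats $h_{ab}$ and the term $G_4$.

To treat $x^\pm_{ab}$, expand $y=\Phi^{-1}F''[e_a,e_b^\pm]$ in the basis $e^{\ii\ell\cdot\ph}\be_c^\varsigma$, $\varsigma=\pm$. Put $b'=\pm b$, $h=\varsigma c-a-b'$ and $\rho=\la\ell,h\ra$. As $y$ is $e^{\ii(a+b')x}$ times a uniformly smooth function, its coefficients satisfy
\begin{equation}\label{decay}
|y_{\ell,c,\varsigma}|\le C_s\rho^{-s}\qquad\forall s,
\end{equation}
uniformly in $a,b$. The number $x^\pm_{ab}$ is the sum of the terms
\[
-\varsigma\,|y_{\ell,c,\varsigma}|^2/\Delta,\qquad \Delta=\om\cdot\ell+\varsigma\Om_c-\Om_a\mp\Om_b,\qquad c\notin\Sigma,
\]
and of terms with $c\in\Sigma$. In the latter, $\Delta=\om\cdot\ell-\Om_a\mp\Om_b$, and $(\ii\Delta)^{-1}$ is replaced by the matrix $(\ii\Delta)^{-1}+(\ii\Delta)^{-2}\Lambda_0$.

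Call a term \emph{exceptional} if $(c,\varsigma)=(a,+)$ or $(c,\varsigma)=(b,\pm)$. In the first case $\Delta=\om\cdot\ell\mp\Om_b$ does not depend on $a$. Up to a factor of modulus one, $y_{\ell,a,+}$ is the Fourier coefficient with index $(\ell,-b')$ of $d^3G[\phi_a,\bar\phi_a,\phi_b^\pm]$, where $\phi_b^+=\phi_b$, $\phi_b^-=\bar\phi_b$. As a sequence in $a$ it has $\ell^2_*$-norm $O(\la\ell,b\ra^{-s})$ for all $s$. By \eqref{dio} these terms form a series of columns which converges absolutely in $\fM_0$. The second case is symmetric.

For all other terms we claim that
\begin{equation}\label{kernel}
|\Delta|^{-1}+|\Delta|^{-2}\le C\gamma^{-2}\rho^{C}k_{ab},\qquad
k_{ab}=\frac1{\la a\ra\la b\ra}+\frac1{\la a\ra\la a-b\ra}+\frac1{\la b\ra\la a-b\ra}.
\end{equation}
Indeed $\Delta=\mathfrak q+O(\rho)$ with $\mathfrak q=\varsigma c^2-a^2\mp b^2$. According to the signs $(\pm,\varsigma)$,
\[
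\begin{array}{llll}
(+,+):&\mathfrak q=2(a+h)(b'+h)-h^2,\qquad&(+,-):&\mathfrak q=-a^2-b^2-c^2,\\
(-,+):&\mathfrak q=2(b'+h)(a-b)+h^2,&(-,-):&\mathfrak q=-2(a+h)(a-b)-h^2 .
\end{array}
\]
In each of the three products, a factor vanishes only for an exceptional term or in the excluded case $a=b$ of $x^-$. So the product $\varpi$ of the two factors satisfies $|\varpi|\ge\frac12\max(|a|,|b|)-|h|$ and $|\varpi|^{-1}\le C\rho^2k_{ab}$. If $\max(|a|,|b|)\ge C\rho^2$ with $C$ large, then $|\Delta|\ge|\varpi|$, or $|\Delta|\ge\frac12\la a\ra\la b\ra$ in the case $(+,-)$, and \eqref{kernel} follows. Otherwise $k_{ab}\ge c\rho^{-4}$ and $\Delta=L\cdot\Om$ with $\la L\ra\le C\rho^2$, so \eqref{kernel} follows from \eqref{dio}.

The kernel $k_{ab}$ is square summable. By \eqref{decay} and \eqref{kernel}, the non-exceptional terms sum to a Hilbert--Schmidt matrix. Each term is continuous in $(Z,G)$, and the majorants are locally uniform. Continuity follows by dominated convergence.
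\end{proof}

In particular the twist matrix of a family belongs to $\fM$.

\section{Nash-Moser iteration}\label{sec:NM}

It is essential that the exponent $Q$ in the next theorem does not depend on the number of sites. The density $G$ may vary in a bounded subset of $C^\infty$.

\begin{theorem}\label{thm:NM}
There is an absolute integer $Q\ge100$ with the following property. Fix $\Sigma$ and constants $C_s$, and let $\varrho>0$ be small enough. Let $Z$ be a Lipschitz family of approximate tori over a compact set $\cK\subset\R^\Sigma$ such that:
\begin{itemize}
\item[\rm(H1)] $\|u\|_s+|\Phi|_s+\|\Om\|+|\Lambda_0|\le C_s$ for all $s$, and the singular values of $W$ are at least $\varrho/C_0$;
\item[\rm(H2)] $\|E\|_0+\|R\|_0\le C_0\varrho^{Q+1}$ and $\sup|\Lambda_0^2|\le\varrho^{Q/2}$;
\item[\rm(H3)] if $\tilde\Om$ is a Lipschitz map from a compact subset of $\cK$ to $\cO$ with $\|\tilde\Om-\Om\|_\cB\le\varrho^2$, then for all $\delta>0$ and all $L\ne0$ of order at most $3$,
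\[
\meas\{|L\cdot\tilde\Om|<\delta\}\le C_0\,\varrho^{-1}\delta\la L\ra^4 .
\]
\end{itemize}
Then there is a compact set $\cK_\infty\subset\cK$ with $\meas(\cK\setminus\cK_\infty)\le C\varrho^2$, and over it a Lipschitz family of $(\varrho^3,d+10)$-diophantine reducible tori. It differs from $Z$ by $O(\varrho^{Q/2})$ in each of the norms in {\rm(H1)}.
\end{theorem}

\begin{proof}
Put $\mu_0=d+30$ and $\sbb_s=1+\|u\|_{s+\mu_0}+|\Phi|_{s+\mu_0}$. As long as $\sbb_0$, $\|\Om\|$ and $|\Lambda_0|$ are bounded, \eqref{tame} gives
\[
\|E\|_s+\|R\|_s+\|\sW\|_s+|\Phi^{\pm1}|_{s+5}\le C_s\sbb_s .
\]
Let $P_\nu=\varrho^{-(3/2)^\nu}$ and $N_\nu=P_\nu^{1/\mu}$. We choose $\mu$, depending on $\Sigma$ and $C_0$, so large that the finitely many powers of $N_\nu$ lost below are at most $P_\nu$. These powers do not depend on $s$.

\smallskip\noindent{\em The step.}
We drop the index $\nu$. We write $A\lessdot A'$ if $A\le CP^cA'$, where $c$ is absolute and $C$ may depend on the indices of the norms involved. Assume (H1) for the norms $\sbb_0$, $\|\Om\|$, $|\Lambda_0|$ and for $W$, with slightly worse constants, and that for some $s_1\ge\mu_0$
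\begin{equation}\label{ind}
\|E\|_0+\|R\|_0\le P^{-Q},\qquad\sup|\Lambda_0^2|\le P^{-Q/2},\qquad N^{-s_1}\sbb_{s_1}\le P^{-2Q}.
\end{equation}
Remove the parameters for which $|L\cdot\Om|<P^{-4}$ for some $L\ne0$ of order at most $2$ with $\la L\ra\le C_1N^2$. By (H3) their measure is at most $C\varrho^{-1}P^{-3}$. On the remaining compact set Lemma \ref{lem:hom} applies with $\delta=P^{-4}$. By the last bound in \eqref{ind}, any quantity whose $s_1$-norm is $\lessdot\sbb_{s_1}$ differs from its truncation by $\lessdot P^{-2Q}$ in the norms of index at most $20$. In particular $\|E\|_{20}+\|R\|_{20}\lessdot P^{-Q}$.

We first examine the tangent vectors. From $\cL\pa u=\pa E$ we get
\[
(\om\cdot\pa-\Lambda)\sW=R\sW+\Phi^{-1}\pa E .
\]
Apply $\cG\Pi_N$, and also take the average of the $\E$-component. Together with the last identity in \eqref{ids} this gives
\begin{equation}\label{tangent}
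\|\sW-W\|_0+|\Lambda_0W|+|\sigma(W,W)|\lessdot P^{-Q}.
\end{equation}
Let $y=\Phi^{-1}E$. By \eqref{ids}, $\sigma(W,y_0)=-\pp{\sW-W}{y}$, which is $\lessdot P^{-2Q}$. Lemma \ref{lem:lin} yields $|\Lambda_0^2|\lessdot P^{-Q}$ and a vector $\hat\om$ with $|\hat\om|\lessdot P^{-Q}$ and $|y_0+W\hat\om|\lessdot P^{-2Q}$.

Next we correct the torus. Put
\[
\zeta=-\cG\Pi_Ny,\qquad \hat u=\Pi_N\Phi\zeta,\qquad u^+=u+\hat u,\qquad\om^+=\om+\hat\om .
\]
Then $\|\hat u\|_0\lessdot P^{-Q}$ and $\|\hat u\|_s\lessdot\sbb_s$. We have
\[
\Phi^{-1}(E+\cL\Phi\zeta+\hat\om\cdot\pa u)=(y-\Pi_Ny)-R\zeta+(\sW-W)\hat\om+(y_0+W\hat\om).
\]
The other terms of $E^+$ are $\cL(\hat u-\Phi\zeta)$, $\hat\om\cdot\pa\hat u$ and the quadratic Taylor remainder of $F$. Hence $\|E^+\|_0\lessdot P^{-2Q}$.

Finally we correct the frame. With $u^+$, $\om^+$ and the old $\Phi$, $\Lambda$, the error in the reduction is
\[
R'=R+\Phi^{-1}(F'(u^+)-F'(u))\Phi-\Phi^{-1}\hat\om\cdot\pa\Phi .
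\]
It satisfies $\|R'\|_{10}\lessdot P^{-Q}$ and $\|R'\|_s\lessdot\sbb_s$. Let $Y=\Pi_N(R'-[R'])$, $X=\cT^{-1}Y$, $\Phi^+=\Phi e^X$ and $\Lambda^+=\Lambda+[R']$. By Lemma \ref{lem:res} this defines an approximate torus. Its error is
\[
R^+=(R'-[R']-Y)+(e^{-X}R'e^X-R')-\int_0^1(e^{-tX}Ye^{tX}-Y)\,dt-e^{-X}\hat\om\cdot\pa e^X .
\]
Since $|X|_0\lessdot P^{-Q}$, $|X|_s\lessdot\sbb_s$ and $X=\Pi_{2N}X$, we get $\|R^+\|_0\lessdot P^{-2Q}$. As $\hat u$ and $X$ are truncated, the loss of derivatives in the definition of $\sbb_s$ and in \eqref{tame} costs only a power of $N$. Altogether, with an absolute constant $c$,
\begin{equation}\label{step}
\|E^+\|_0+\|R^+\|_0\le CP^{c-2Q},\qquad |(\Lambda_0^+)^2|\le CP^{c-Q},\qquad \sbb_s^+\le C_sP^c\,\sbb_s\quad\forall s .
\end{equation}
Moreover $\hat u$, $X$ in the norms of index $\mu_0+10$, and the changes of $\Om$, $\Lambda_0$, $W$, are at most $CP^{c-Q}$.

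\smallskip\noindent{\em Convergence.}
Take $Q=4c+100$ and $s_1\ge\mu(2Q+3c+1)+\mu_0$. The last bound in \eqref{step} gives, at step $\nu$ and for every $s$,
\[
\sbb_s\le C_s^{\nu+1}\prod_{i<\nu}P_i^c\le C_s'P_\nu^{3c},
\]
with $C'_s$ independent of $\varrho$. For small $\varrho$, \eqref{ind} therefore holds for all $\nu$, the low norms remain bounded, and (H3) remains applicable. Interpolating between $P_\nu^{c-Q}$ in the norm of index $0$ and $C_{s'}P_\nu^{4c}$ in a norm of large index $s'$, we get $\|\hat u\|_s+|X|_s\le C_sP_\nu^{-Q/2}$ for every $s$. By \eqref{tame} the approximate tori converge in all norms. The limit has $E=0$, $R=0$, and $\sW=W$ by \eqref{tangent}. The removed set has measure $O(\varrho^2)$.

There are $O(N^{d+3})$ vectors $L$ of order at most $3$ with $\la L\ra\le N$. By (H3) for the limit frequencies, imposing \eqref{dio} with $(\gamma,\tau)=(\varrho^3,d+10)$ removes another set of measure $O(\varrho^2)$.
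\end{proof}

\section{Opening of a normal mode}\label{sec:open}

Put $M=3Q+6$. Fix $n\ge0$ and write $j=j_{n+1}$. We call $L\ne0$ \emph{$n$-admissible} if
\[
|L_j|\le M,\qquad\sum_{a\notin S_{n+1}}|L_a|\le3 .
\]
In this section $Z=Z(\xi)$ is a Lipschitz family of reducible tori with sites $S_n$, parametrized by its actions over a compact set $\cK$. We assume that \eqref{dio} holds, with fixed constants, for all $n$-admissible $L$. The new angle is $\theta=\ph_j$. The \emph{trivial extension} of $Z$ is the approximate torus $(u,\Phi\cR_j(\theta),\Om,\Lambda_0\oplus0)$ with sites $S_{n+1}$. Its errors vanish. Put $\hat W_j=-\ii\be_j^++\ii\be_j^-$.

\begin{proposition}\label{prop:formal}
There is a family $Z(\xi,r)$ of approximate tori with sites $S_{n+1}$, smooth in $r$ near $0$ with values in the Lipschitz families over $\cK$, such that $Z(\xi,0)$ is the trivial extension and:

\noindent$(i)$ $E$, $R$ and $\sW-W$ are $O(r^{Q+2})$ in all norms, and $\sup|\Lambda_0^2|=O(r^{Q-1})$;

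\noindent$(ii)$ $u(r)=u+r(e_je^{-\ii\theta}+{\rm c.c.})+O(r^2)$, $W_j=r\hat W_j+O(r^2)$, and $I(u(r))=(\xi,r^2)+O(r^3)$;

\noindent$(iii)$ $\Om(r)=\Om+r^2\Om'+O(r^3)$, where $\Om':\cK\to\cB_0$ is Lipschitz and coincides almost everywhere with the column $j$ of $\cA$;

\noindent$(iv)$ the coefficients of $r^i$ in $u(r)$ and in $\Phi(r)^{\pm1}$ are trigonometric polynomials in $\theta$ of degree at most $i$ and $3i+1$, respectively.
\end{proposition}

\begin{proof}
Let $u_1=e_je^{-\ii\theta}+{\rm c.c.}$ and start with $u+ru_1$, whose error is $O(r^2)$. Suppose that $E=r^iE_i+O(r^{i+1})$, where $2\le i\le Q+1$ and $E_i$ has degree at most $i$ in $\theta$. Add $r^iu_i$ to the torus, $r^i\alpha$ to the old frequencies and $r^{i-1}\beta$ to $\Om_j$. This adds to $E_i$ the expression
\[
(\cL+\Om_j\pa_\theta)u_i+\alpha\cdot\pa u+\beta\,\pa_\theta u_1 .
\]
The lowest order terms of the second identity in \eqref{ids} give $\pp{E_i}{\pa_ku}=0$, $k\in S_n$, and $\pp{E_i}{\pa_\theta u_1}=0$. So $((\Phi\cR_j)^{-1}E_i)_0$ is $\sigma$-orthogonal to the Lagrangian subspace spanned by the $W_k$ and $\hat W_j$, and hence lies in it. It can be cancelled by $\alpha$ and $\beta$. The rest of $E_i$ is cancelled by Lemma \ref{lem:hom}$(ii)$ for the trivial extension, which involves only admissible $L$. Since $\cL+\Om_j\pa_\theta$ acts separately on the harmonics of $\theta$, $u_i$ has degree at most $i$. For $i=2$ only the harmonics $0,\pm2$ occur, so $\beta=0$. We choose the $\theta$-average of $u_2$, and $\alpha$, to be the solution of \eqref{hartree} with $b=j$. This gives the claim on the actions.

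With this torus and these frequencies, and with the frame and normal form of the trivial extension, $R=O(r)$. The coefficient of $r^i$ in $R$ has degree at most $i+2\le3i$. Suppose that $R=r^iR_i+O(r^{i+1})$, $1\le i\le Q+1$. Let $X_i=\cT^{-1}(R_i-[R_i])$, where $\cT$ belongs to the trivial extension. Replace the frame $\Phi$ by $\Phi e^{r^iX_i}$ and $\Lambda$ by $\Lambda+r^i[R_i]$, which is allowed by Lemma \ref{lem:res}. Then $R=O(r^{i+1})$. Degrees add under products, so the coefficient of order $i'$ in $R$ keeps having degree at most $3i'$. This gives $(iv)$ and shows that only admissible $L$ occur. Between two normal sites $R_1$ has only the harmonics $\pm1$, so $\Om(r)=\Om+O(r^2)$. Lemma \ref{lem:twist} gives $(iii)$.

Finally $(\om(r)\cdot\pa-\Lambda(r))\sW=O(r^{Q+2})$. If $\sW-W$ had a first nonzero Taylor coefficient of order at most $Q+1$, it would have degree at most $M$, would have zero $\E$-average, and would be annihilated by $\om(0)\cdot\pa-\Lambda(0)$. This is impossible by \eqref{dio}. So $\sW-W$, $\Lambda_0W$ and $\sigma(W,W)$ are $O(r^{Q+2})$, and Lemma \ref{lem:lin} bounds $\Lambda_0^2$.
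\end{proof}

The tori obtained from $Z(\xi,r)$ have diophantine constants of size $r^3$. We shall use the following observation to improve them. Suppose that, for some $L$,
\[
|L\cdot\Om|\ge\gamma\la L\ra^{-\tau},\qquad\sup\|\Om^+-\Om\|_\cB\le C\varrho^2,\qquad|L\cdot\Om^+|\ge\varrho^3\la L\ra^{-\tau'} .
\]
Then, with $\gamma'>0$ independent of $\varrho$ and $L$,
\begin{equation}\label{upgrade}
|L\cdot\Om^+|\ge\gamma'\la L\ra^{-\tau'-2\tau-2}.
\end{equation}
Indeed, either $C'\varrho^2\la L\ra\le\frac12\gamma\la L\ra^{-\tau}$ and the first inequality persists with $\gamma/2$, or $\varrho^3\ge\gamma'\la L\ra^{-2\tau-2}$.

\begin{proposition}\label{prop:opencont}
Let $r\in[\varrho,2\varrho]$, and let $Z^+$ be a $(\varrho^3,\tau')$-diophantine reducible torus which differs from $Z(\xi,r)$ by $O(\varrho^{Q/2})$ in all norms. Then, on the indices outside $S_{n+1}$, $\cA^\perp(Z^+)-\cA^\perp(Z(\xi))$ tends to $0$ in $\fM_0$ as $\varrho\to0$, uniformly in $\xi$, $r$ and $Z^+$.
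\end{proposition}

\begin{proof}
By compactness and Proposition \ref{prop:cont} it suffices to consider a sequence with $\varrho\to0$ and $\xi\to\xi_*$. Then $Z^+$ converges in all norms to the trivial extension of $Z(\xi_*)$. We go through the proof of Proposition \ref{prop:cont} for $Z^+$. The term $G_4$ converges.

For the last three terms of \eqref{hab} we need the convergence of $\zeta^b$ in $\ell^2_*$. The unperturbed $\phi_b$ does not depend on $\theta$, so
\[
g_j^b=\pp{\pa_\theta(\phi_b^{\rm new}-\phi_b)}{\overline{\phi_b^{\rm new}-\phi_b}}=O(r^2)\quad\text{in }\ell^2_* .
\]
The new equation for $\zeta^b$ is thus $\sigma(\hat W_j+O(r),\zeta^b)=O(r)$. The system has full rank in the limit, and its minimal solution converges to the old one.

There remain $\pp{y^a}{\cG y^b}$ and $x^\pm_{ab}$, which are sums over the harmonics $m$ of $\theta$. By Proposition \ref{prop:formal}$(iv)$, the Taylor coefficients of order at most $Q+1$ of $\Phi^{-1}F''[e_a,e_b^\pm]$ have degree at most $M$. Hence its harmonics $|m|>M$ are $O(\varrho^{Q/2})$ in all the norms used in the proof of Proposition \ref{prop:cont}. The inverse divisors cost at most $\varrho^{-6}$ and a fixed number of derivatives, by \eqref{dio} and \eqref{kernel}. So these harmonics contribute $o(1)$.

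For $|m|\le M$ the divisors correspond to $n$-admissible $L$. By \eqref{upgrade} they satisfy a diophantine bound independent of $\varrho$. By dominated convergence these terms tend to the same expressions evaluated at the trivial extension. There the source terms are the old ones multiplied by $\cR_j(\theta)^{-1}$. The component along $\be_j^\varsigma$ has the harmonic $m=\varsigma$ only, which restores the summand $\varsigma\Om_j$ in its divisor. So the limits are the old expressions.
\end{proof}

\section{Measure estimates}\label{sec:meas}

Call a pair $(\Om,\cA)\in\cO\times\fM$ \emph{degenerate} if for some $n\ge0$ and some $n$-admissible $L$
\begin{equation}\label{deg}
L\cdot\Om=0\qquad\text{and}\qquad(L^t\cA)_k=0\quad\forall k\in S_n .
\end{equation}
Let $\cU$ be the complement of the closure of the set of degenerate pairs. It is an open set, and it does not depend on $n$.

\begin{proposition}\label{prop:nondeg}
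If $\xi$ satisfies {\rm(G1)--(G4)}, then $(\Om^0(\xi),\cA^0(\xi))\in\cU$.
\end{proposition}

\begin{proof}
Suppose that a sequence of degenerate pairs $(\Om,\cA)$ converges to $(\Om^0,\cA^0)$, with associated $n$ and $L$. We pass to subsequences freely. Let $\ell$ be the restriction of $L$ to $S_n$ and $\mu=\sum_aL_a$. Note that $|L-\ell|_1\le M+3$.

\smallskip\noindent{\em Step 1: $|L|_1$ is bounded, and $\ell=0$ if $n\to\infty$.}
If $n$ is constant, the first claim follows from \eqref{deg} and (G2). Let $n\to\infty$, suppose that $\ell\ne0$, and put $\rho=|\ell|_2+|\mu|\ge1$. Write $\cA-\cA^0=\kappa+\alpha_a+\beta_b+K_{ab}$, with all four terms tending to $0$. Let $\mathbf 1_n$ be the indicator function of $S_n$. Then \eqref{deg} gives
\[
(BL)|_{S_n}=\lambda\mathbf 1_n+o(\rho)\quad\text{in }\ell^2,\qquad\lambda:=(4+\kappa)\mu+\alpha\cdot L .
\]
So $|\lambda|\le C\rho|S_n|^{-1/2}$, and therefore $\mu=o(\rho)$. Any weak limit $v$ of $L/\rho$ satisfies $Bv=0$. By (G3), $v=0$ and $(B-2)L=o(\rho)$. Hence $2\ell=\lambda\mathbf 1_n+o(\rho)$. Summing over $S_n$ we get
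\[
2\mu+O(1)=\lambda|S_n|+o(\rho|S_n|^{1/2}),
\]
so $\lambda|S_n|^{1/2}=o(\rho)$. Thus $|\ell|_2=o(\rho)$ and $\rho=o(\rho)$, a contradiction.

\smallskip\noindent{\em Step 2: the support of $L$ tends to infinity.}
We may write $L=L'+L''$, where $L'$ is fixed, the support of $L''$ tends to infinity, and $\mu''=\sum L''_a$ is fixed. Then
\[
0=L\cdot\Om=L'\cdot\Om^0+\mu''c_0(\Om^0)+\sum L_a''a^2+o(1).
\]
By (G1), $L'=0$ and $\mu''=0$. Hence eventually $\ell=0$, $\sum L_a=0$ and $\sum L_aa^2=0$. Moreover $a_0:=\min\{|a|:L_a\ne0\}\to\infty$.

\smallskip\noindent{\em Step 3: the remaining resonances.}
Let $j=j_{n+1}$. By the ordering of the sites, $L$ is supported in $|a|\ge|j|$, and $\sum L_a(a^2-j^2)=0$. The part of $L$ in $|a|>|j|$ is zero or has entries of both signs, and its $\ell^1$-norm is at most $3$. This leaves two possibilities:
\begin{itemize}
\item[(a)] $L=m(1_j-1_{-j})+m'(1_b-1_{-b})$ with $|b|>|j|$ and $|m'|\le1$, where $|m|\le1$ if $m'\ne0$;
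\item[(b)] $\pm L=1_a+1_b-1_c-1_j$ with $|a|,|b|>|j|$ and $a^2+b^2=c^2+j^2$.
\end{itemize}
Put $s_i=\sum L_aa^{-i}$. We claim that
\begin{equation}\label{moments}
|s_2|+|s_3|\ge C^{-1}a_0^{-4},\qquad|s_4|\le3a_0^{-2}|s_2| .
\end{equation}
In case (a), $s_2=s_4=0$ and $s_3=2mj^{-3}+2m'b^{-3}$, so the claim is clear. In case (b), for any smooth function $\phi$,
\[
\pm\sum_{a'}L_{a'}\phi(a'^2)=-\int_0^{a^2-j^2}\!\!\int_0^{b^2-j^2}\phi''(j^2+s+t)\,ds\,dt ,
\]
and both upper limits are at least $2|j|$. The claim follows on taking $\phi(y)=y^{-1}$ and $\phi(y)=y^{-2}$.

The columns of $\cA$ with index in $S$ converge in $\cB_0$ to those of $\nabla_\xi\Om^0$, and their $\ell^2$ remainders tend to $0$ on the support of $L$. As $\sum L_a=0$, the second condition in \eqref{deg}, restricted to $k\in S$, reads
\[
0=s_2(\nabla c_2+o(1))+s_3(\nabla c_3+o(1))+O(s_4)+o(a_0^{-4}).
\]
This contradicts (G4) and \eqref{moments}.
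\end{proof}

For $v\in\R^{S_n}$ we write $\cA v=\sum_{k\in S_n}v_k\cA_{\cdot k}$.

\begin{lemma}\label{lem:meas}
Let $(\Om_*,\cA_*)\in\cU$ and $n\ge0$, and suppose that the columns of $\cA_*$ with index in $S_n$ belong to $\cB_0$. There are $\eta,C>0$ with the following property. Let $\cK\subset\R^{S_n}$ be a compact set of diameter at most $1$, and let $\Om:\cK\to\cO$ satisfy, for all $\xi,\xi'\in\cK$,
\begin{equation}\label{secant}
\|\Om(\xi)-\Om_*\|_\cB\le\eta,\qquad\|\Om(\xi)-\Om(\xi')-\cA_*(\xi-\xi')\|_\cB\le\eta|\xi-\xi'| .
\end{equation}
Then $\meas\{|L\cdot\Om|<\delta\}\le C\delta\la L\ra^4$ for all $\delta>0$ and all $n$-admissible $L$.
\end{lemma}

\begin{proof}
Let $\|L\|_*\ge C^{-1}\la L\ra^{-4}$ be the norm of $L$ as a functional on $\cB_0$, attained at a unit vector $f$. Let $v=(L^t\cA_*)|_{S_n}$. The pair
\[
\Om_*-\frac{L\cdot\Om_*}{\|L\|_*}f,\qquad\cA_*-\frac{f\otimes v}{\|L\|_*}
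\]
is degenerate. As $\cU$ is open, $|L\cdot\Om_*|+|v|\ge4\eta\|L\|_*$ for some $\eta>0$ independent of $L$. If $|L\cdot\Om_*|\ge2\eta\|L\|_*$, then $|L\cdot\Om|\ge\eta\|L\|_*$ on $\cK$, and the claim is trivial. Otherwise $|v|\ge2\eta\|L\|_*$. On each line parallel to $v$ we then have $|L\cdot\Om(\xi)-L\cdot\Om(\xi')|\ge\eta\|L\|_*|\xi-\xi'|$, and Fubini's theorem applies.
\end{proof}

\begin{corollary}\label{cor:ae}
Let $\Om$ be a Lipschitz map from a compact subset of $\R^{S_n}$ to $\cO$. Suppose that for almost every $\xi$ there is a matrix $\cA$ with $(\Om(\xi),\cA)\in\cU$ whose columns in $S_n$ are $\nabla\Om(\xi)$. Then for almost every $\xi$ there is $\gamma>0$ such that \eqref{dio} holds with $\tau=|S_n|+10$ for all $n$-admissible $L$.
\end{corollary}

\begin{proof}
By the theorems of Lusin and Egorov, up to a null set the domain is a countable union of compact sets on which $\Om$ is uniformly differentiable with continuous derivative. Each of them is covered, up to a null set, by countably many pieces on which \eqref{secant} holds. Sum the estimate of Lemma \ref{lem:meas} with $\delta=\gamma\la L\ra^{-\tau}$ over $L$, and let $\gamma\to0$.
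\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

A \emph{good family at stage $n$} is a Lipschitz family of reducible tori of \eqref{pnls} with sites $S_n$ that has the following properties. It is parametrized by its actions over a compact set of positive measure. The tori are embedded, and diophantine with fixed constants. For almost every parameter, $(\Om,\cA)\in\cU$.

\subsection{The first step}

By Corollary \ref{cor:gen} and Proposition \ref{prop:nondeg}, $(\Om^0,\cA^0)\in\cU$ almost everywhere in $\Pi_S$. By Corollary \ref{cor:ae} we can cover $\Pi$, up to measure $\delta/2$, by finitely many disjoint compact subsets $\cK$ of positive measure on which $\Om^0$ is diophantine with fixed constants. By Lemma \ref{lem:base} and Proposition \ref{prop:cont}, $\cA^0$ is continuous on such sets. So we may also assume that on each $\cK$ the pair $(\Om^0,\cA^0)$ stays in a ball around some $(\Om_*,\cA_*)$ whose double lies in $\cU$, and that \eqref{secant} holds with $\eta/2$.

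Regard the family of Lemma \ref{lem:base} as a family of approximate tori of \eqref{pnls}. Its errors are $O(\e)$, and $\Lambda_0^2=0$. Thus (H1), (H2) hold with $\varrho=\e^{1/(Q+1)}$, and (H3) holds by Lemma \ref{lem:meas}. Theorem \ref{thm:NM} gives reducible tori which are $O(\varrho^{Q/2})$-close to the unperturbed ones, outside a set of measure $O(\varrho^2)$. As $\varrho^{Q/2}\le\e^{1/3}$, this proves item $(i)$ for small $\e$. The normal frequencies are distinct by \eqref{dio}.

The actions of the new tori are $\xi+O(\varrho^{Q/2})$ in the Lipschitz norm, so we can use them as parameters. The tangential columns of the new twist matrix are then almost everywhere $o(1)$-close in $\cB_0$ to those of $\cA^0$. By \eqref{upgrade} the new tori are diophantine with constants independent of $\e$. By Proposition \ref{prop:cont} and compactness, their matrices $\cA^\perp$ are uniformly $o(1)$-close to the unperturbed ones. Hence for small $\e$ each piece gives a good family at stage $0$. This fixes $\e_0$, and from now on $\e$ is fixed.

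We define $\Pi_\e$ as the support of Lebesgue measure restricted to the set of retained $\xi$. Thus each neighborhood of a point of $\Pi_\e$ contains a good family at stage $0$.

\subsection{The inductive step}

\begin{proposition}\label{prop:ind}
Let a good family at stage $n$ over $\cK_n$ be given, and let $j=j_{n+1}$. For all small $\varrho>0$ there are a good family at stage $n+1$, over a set $\cK_{n+1}$, and a continuous map $(\xi,r):\cK_{n+1}\to\cK_n\times[\varrho,2\varrho]$, such that in all supremum norms
\begin{equation}\label{close}
u^+=u+r(e_je^{-\ii\theta}+{\rm c.c.})+O(\varrho^2),\qquad\Phi^+=\Phi\cR_j(\theta)+O(\varrho),\qquad\Om^+=\Om+O(\varrho^2).
\end{equation}
Here $u,e_j,\Phi,\Om$ are evaluated at $\xi$, and the constants do not depend on $\varrho$.
\end{proposition}

\begin{proof}
By Corollary \ref{cor:ae} and the theorems of Lusin and Egorov, there is a compact set $\cK'\subset\cK_n$ of positive measure with these properties. The bound \eqref{dio} holds on it for all $n$-admissible $L$ with fixed constants. The map $\Om$ is uniformly differentiable, and $\cA$ is defined and continuous, with $(\Om,\cA)\in\cU$. After discarding a null set and shrinking $\cK'$, the map $\Om'$ of Proposition \ref{prop:formal} equals the column $j$ of $\cA$ everywhere on $\cK'$.

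Let $\xi_*\in\cK'$ be a density point, and $(\Om_*,\cA_*)=(\Om,\cA)(\xi_*)$. The columns of $\cA_*$ with index in $S_{n+1}$ belong to $\cB_0$. Let $\eta_1>0$ be small compared with the constant $\eta$ of Lemma \ref{lem:meas} at stage $n+1$, and with the distance of $(\Om_*,\cA_*)$ from the complement of $\cU$. Intersect $\cK'$ with a ball around $\xi_*$ so small that $\Om$, $\cA$ and $\Om'$ vary by at most $\eta_1$, and that \eqref{secant} holds at stage $n$ with $\eta_1$.

Consider $Z(\xi,r)$ on $\cK'\times[\varrho,2\varrho]$, a set of measure $\varrho\meas\cK'$. By Proposition \ref{prop:formal} it satisfies (H1) and (H2). Let $\tilde\Om$ be as in (H3), and use the variables $(\xi,t)$ with $t=r^2$. Then
\[
\tilde\Om=\Om(\xi)+t\,\Om'(\xi)+\text{a remainder with Lipschitz norm }O(\varrho).
\]
So $\tilde\Om$ satisfies \eqref{secant} at stage $n+1$ with the constant $C\eta_1+O(\varrho)$, where $C$ depends only on $n$. A nonzero vector of order at most $3$ with respect to $S_{n+1}$ is $(n+1)$-admissible. Hence Lemma \ref{lem:meas} and $dr=dt/2r$ give (H3). Theorem \ref{thm:NM} yields a Lipschitz family of diophantine reducible tori satisfying \eqref{close}. The removed set has measure $O(\varrho^2)$, so the remaining set has positive measure.

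The new actions are $(\xi,t)$ plus a map with Lipschitz norm $O(\varrho)$. We take them as parameters, which defines $\cK_{n+1}$. In these parameters \eqref{secant} still holds with $C\eta_1+O(\varrho)$. So, almost everywhere, the columns of the new twist matrix with index in $S_{n+1}$ are that close to those of $\cA_*$ in $\cB_0$. The same holds for the corresponding rows, by the definition of $\cA$ and the symmetry of $\cA^\perp$. The remaining block is $(C\eta_1+o(1))$-close to that of $\cA_*$ by Proposition \ref{prop:opencont}. Therefore $(\Om^+,\cA^+)\in\cU$ almost everywhere, for small $\varrho$.

It remains to see that $u^+$ is injective. Suppose that it takes the same value at two points which differ by $(\Delta\ph,\Delta\theta)$. As $u$ is an embedding, $|\Delta\ph|=O(r)$. The vectors $\pa_ku$, $e_j$, $\bar e_j$ are uniformly linearly independent. So \eqref{close}, used in $C^1$, gives
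\[
|\Delta\ph|+r|\Delta\theta|\le Cr(|\Delta\ph|+r|\Delta\theta|),
\]
and the two points coincide.
\end{proof}

\subsection{Passage to the limit}

Fix a point of $\Pi_\e$, and $s$, $\eta$ as in item $(ii)$. Start from a good family at stage $0$ whose tori are $\eta/2$-close in $H^s$ to the given one. We apply Proposition \ref{prop:ind} repeatedly, with numbers $\varrho_n$ to be chosen. All functions are regarded as functions on $\T^\Z$.

A point of $\cK_n$ determines its predecessors, and hence amplitudes $r_a$ for $a\in S_n\setminus S$. Put $r_k=1$ for $k\in S$. Define $T_n(\ph):\ell^2(\Z,\R)\to L^2(\T,\C)$ by
\[
T_n1_a=r_a^{-1}\pa_au_n\quad(a\in S_n),\qquad T_n1_a=-\ii e^{-\ii\ph_a}\Phi_n\be_a^++{\rm c.c.}\quad(a\notin S_n).
\]
The range of $T_n$ is the image under $\Phi_n$ of a Lagrangian subspace, and $T_n$ is bounded below. Thus $(\alpha,\beta)\mapsto T_0\alpha+\ii T_0\beta$ is an isomorphism from $\ell^2\times\ell^2$ onto $L^2$, with a uniformly bounded inverse. By \eqref{close}, $\|T_{n+1}-T_n\|\le C_n\varrho_n$.

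Once $\cK_n$ is constructed, choose $c_n>0$ so that on $\cK_n$:
\begin{itemize}
\item $\|u_n(\ph)-u_n(\ph')\|_{L^2}\ge3c_n$ whenever $\ph,\ph'\in\T^{S_n}$ have distance at least $1/(n+1)$;
\item $|\ell\cdot\om_n|\ge2(n+1)c_n$ for all $\ell\in\Z^{S_n}$ with $0<|\ell|_1\le n+1$.
\end{itemize}
This is possible by compactness. We also require $c_0\le\eta/2$, and that the above isomorphism property persists under perturbations of $T_0$ of size $c_0$. Then choose $\varrho_n$ so small that the changes at step $n$ are at most $2^{-n-1}\min_{i\le n}c_i$. This refers to $u$ in $C^{n+1}(\T^{S_{n+1}},H^{n+s})$, to $\Om$ in $\cB$ and in $\ell^\infty$, and to $T$ in the operator norm.

The inverse limit of the nonempty compact sets $\cK_n$ is nonempty. Along one of its points, $u_n$ converges uniformly to a map $U$ in every $H^{s'}$, together with each derivative $\pa_a$. The frequencies converge to some $\om\in\cO$, and $T_n$ converges to some $T$. The solutions $u_n(\ph+\om_nt)$ converge to $U(\ph+\om t)$ locally uniformly in $t$, so the latter solves \eqref{pnls}. The total change after step $n$ is at most $c_n$. The two conditions on $c_n$ therefore imply that $U$ is injective and that $\om$ is rationally independent.

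Finally $T1_a=r_a^{-1}\pa_aU$. The range of $T$ is isotropic, because the ranges of all $T_n$ are. The map $(\alpha,\beta)\mapsto T\alpha+\ii T\beta$ is an isomorphism onto $L^2$. So the closed span of the $\pa_aU$ is Lagrangian. The distance estimate follows from $c_0\le\eta/2$, and the asymptotics of $\om_a$ from $\om\in\cO$. Theorem \ref{main} is proved. \qed

\medskip\noindent{\em Proof of Corollary \ref{cor}.}
The set $\Psi^{-1}(\cT_I)$ is compact in $h^s$, and $\Psi$ is continuous. Hence for $S=\{-J,\dots,J\}$ with $J$ large there is a closed ball $\Pi\subset\Pi_S$ all of whose tori lie within Hausdorff distance $\eta/2$ of $\cT_I$. Apply Theorem \ref{main} with $\delta<\meas\Pi$. \qed

\end{document}
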